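\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\e{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Means and dispersions of orthonormal bases]
{On time-frequency means of orthonormal bases with bounded dispersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
H. S. Shapiro asked which time-frequency means and dispersions an orthonormal
basis can have. We describe the means of all bases of $L^2(\R^d)$ with bounded
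dispersions. They are the sequences $(z_n)$ of upper Beurling density strictly
less than one such that $\sum_n(1+|z_n|^2)^{-1}=\infty$. Bounded dispersions
above a threshold can be prescribed as well. The strict inequality comes from a
Balian--Low theorem for arbitrary orthonormal sequences, with a sharp
logarithmic bound.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the first two moments of a function in time and in
frequency. Consider the selfadjoint operators
\[
Z_jf=x_jf,\qquad Z_{d+j}f=\frac1{2\pi i}\frac{\partial f}{\partial x_j},
\qquad 1\le j\le d,
\]
on $L^2(\R^d)$, and let $\cD$ be the intersection of their domains. The
\emph{means} and \emph{dispersions} of a unit vector $f\in\cD$ are
\[
\mu_j(f)=\langle Z_jf,f\rangle,\qquad
\Delta_j(f)=\|(Z_j-\mu_j(f))f\|,\qquad 1\le j\le 2d.
\]
We write $\mu(f)=(\mu_j(f))_j\in\R^{2d}$ and $\Delta(f)=\max_j\Delta_j(f)$. For
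one function, these quantities are constrained only by Heisenberg's inequality
$\Delta_j(f)\Delta_{d+j}(f)\ge1/(4\pi)$. The elements of an orthonormal basis,
on the other hand, have to share the phase space $\R^{2d}$ and also to exhaust
it. In 1991, Shapiro \cite{Shapiro} asked, for $d=1$, which four sequences of
real numbers are the means and dispersions of an orthonormal basis. See
\cite{Powell} and \cite{JP} for published accounts of the question.

The case of bounded dispersions is the classical one, and its study predates the
question. One usually pictures a well localized basis as a partition of the
phase space into cells of unit volume, so that the means have density one. The
Balian--Low theorem \cite{Balian,Low} shows that this picture cannot be realized
by the time-frequency shifts of a single function along $\Z^2$. The failure is
narrow, since the moments of such a function may diverge only logarithmically
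\cite{BCGP}. The corresponding lower bound for its tails is due to Nitzan and
Olsen \cite{NO}. For irregular sets of shifts of a function from Feichtinger's
algebra, strict density inequalities were proved in \cite{AFK} and \cite{GOR}.
That algebra does not contain $\cD$.

Once the group structure is given up, the situation changes. Bourgain
\cite{Bourgain} constructed an orthonormal basis of $L^2(\R)$ whose dispersions
are bounded, and even arbitrarily close to Heisenberg's bound. Gr\"ochenig and
Malinnikova \cite{GM} showed that no Riesz basis of $L^2(\R^d)$ has bounded
central moments of an order greater than $2d$, so Bourgain's result sits at an
endpoint. As noted in \cite{JP}, the means are difficult to control in his
construction.

Several restrictions on the means are known. Shapiro proved that the means and
dispersions of an infinite orthonormal sequence cannot all be bounded, and
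Jaming and Powell \cite{JP} found a sharp quantitative form of this fact. Powell
\cite{Powell} proved that a basis of $L^2(\R)$ with bounded dispersions cannot
have bounded time means. Further results of this kind, also in higher
dimensions, were obtained by Malinnikova \cite{Mal}. These results do not
determine which sequences of means occur. In particular, they do not say whether
the means can form the lattice $\Z^2$.

Our main result gives a complete description. For a sequence
$z=(z_n)_{n=1}^\infty\subset\R^{2d}$, with repetitions allowed, its upper
Beurling density is
\[
D^+(z)=\limsup_{\rho\to\infty}\ \sup_{w\in\R^{2d}}
\frac{\#\{n:|z_n-w|\le\rho\}}{|B_\rho|},
\]
where $|B_\rho|=(\pi\rho^2)^d/d!$ is the volume of a ball of radius $\rho$.

\begin{theorem}\label{main}
For a sequence $z=(z_n)_{n=1}^\infty\subset\R^{2d}$ the following are
equivalent.
\begin{itemize}
\item[(i)] There is an orthonormal basis $(e_n)_{n=1}^\infty\subset\cD$ of
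$L^2(\R^d)$ such that $\mu(e_n)=z_n$ for all $n$ and $\sup_n\Delta(e_n)<\infty$.
\item[(ii)] There is a Riesz basis of unit vectors with the same properties.
\item[(iii)] One has $D^+(z)<1$ and
\begin{equation}\label{bla}
\sum_{n=1}^\infty\frac1{1+|z_n|^2}=\infty.
\end{equation}
\end{itemize}
\end{theorem}

Thus the density suggested by the picture of unit cells never occurs, while
every smaller density does. The case of lattices deserves a separate statement.

\begin{corollary}\label{lattice}
A full rank lattice in $\R^{2d}$, with each point taken once, is the sequence of
means of an orthonormal basis with bounded dispersions if and only if its
covolume is greater than $1$.
\end{corollary}

Theorem \ref{main} follows from two more precise statements. The first is a
Balian--Low theorem which assumes neither completeness nor any relation between
the functions.

\begin{theorem}\label{density}
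Let $(\psi_n)_{n=1}^\infty\subset\cD$ be a Riesz sequence of unit vectors with
bounds $A$ and $B$, and let $\Delta(\psi_n)\le\sigma$ for all $n$. Then
\begin{equation}\label{gap}
D^+\bigl((\mu(\psi_n))_{n=1}^\infty\bigr)\le1-e^{-C\sigma^2},
\end{equation}
where $C$ depends only on $d$, $A$ and $B$.
\end{theorem}

So density $1-\e$ requires $\sigma^2$ of order at least $\log(1/\e)$. This order
is attained, see Proposition \ref{sharp} below. The second statement shows that
all of Shapiro's data can be prescribed exactly.

\begin{theorem}\label{exact}
Let $z=(z_n)_{n=1}^\infty\subset\R^{2d}$ satisfy $D^+(z)<1$ and \eqref{bla}.
Then there is $\sigma_0=\sigma_0(z)$ with the following property. For every
bounded family of numbers $\sigma_{n,j}\ge\sigma_0$ there is an orthonormal
basis $(e_n)_{n=1}^\infty\subset\cD$ of $L^2(\R^d)$ such that
\begin{equation}\label{data}
\mu(e_n)=z_n,\qquad\Delta_j(e_n)=\sigma_{n,j},\qquad1\le j\le2d,
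\end{equation}
for all $n$.
\end{theorem}

The proof of Theorem \ref{density} rests on the commutation relation between
$Z_1$ and $Z_{d+1}$. This relation is also behind Battle's proof \cite{Battle}
of the Balian--Low theorem, and it plays the role that the Chern number plays
for Wannier functions \cite{MPPT}. We apply it to finite-dimensional subspaces
that are invariant up to an error of controlled norm and small rank. This yields
an estimate at each scale, in the spirit of \cite{NO}, and summing over the
scales produces the logarithm.

In the proof of Theorem \ref{exact}, completeness is achieved by giving each new
vector a small component along the part of a test function not yet spanned. This
device goes back to Stout \cite{Stout} and Bourgain \cite{Bourgain}. M\"uller
and Tomilov \cite{MT19,MT25} combined it with exact corrections to prescribe
diagonals of bounded operators, and \eqref{bla} is an analogue of the
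Blaschke-type condition of \cite{MT19}. In our setting the density may be close
to one, which leaves no room to correct the vectors separately. We therefore let
large groups of vectors share a few spare directions, and use Brouwer's theorem.

We do not answer Shapiro's question in its full generality. Unbounded
dispersions are not treated, and we do not determine the least possible
$\sigma_0(z)$. By Theorem \ref{density}, it cannot be bounded independently of
$z$.

\section{Notation and conventions}

Inner products are linear in the first variable. The coordinates of $z_n$ are
denoted by $z_{n,j}$, and the standard basis vectors of a coordinate space by
$\delta_n$. For an operator $T$ we write $\|T\|$ for its norm and
$\|T\|_{\rm HS}$ for its Hilbert--Schmidt norm. We set $x_+=\max\{x,0\}$.

A finite or infinite sequence $(\psi_n)$ is a Riesz sequence with bounds $A,B>0$
if
\[
A\sum_n|c_n|^2\le\Bigl\|\sum_nc_n\psi_n\Bigr\|^2\le B\sum_n|c_n|^2
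\]
for all finitely supported $(c_n)$. For unit vectors this forces $A\le1\le B$. A
Riesz basis is a complete Riesz sequence.

For $\lambda=(\lambda',\lambda'')\in\R^d\times\R^d$ let
\[
(W(\lambda)f)(x)=e^{2\pi i\lambda''\cdot x}f(x-\lambda').
\]
Then $(Z_j-\lambda_j)W(\lambda)=W(\lambda)Z_j$. Hence $W(\lambda)$ shifts the
means by $\lambda$ and preserves the dispersions.

\section{Preliminaries}

We begin by recalling standard properties of the operators $Z_j$, see e.g.\
\cite[Chapter 1]{Folland}. On the Schwartz class, $[Z_j,Z_{d+j}]=i/(2\pi)$ for
$j\le d$, and all other pairs commute. The unitary groups $e^{isZ_j}$ act on
$\cD$ continuously in the graph norm, and
\begin{equation}\label{weyl}
Z_le^{isZ_j}=e^{isZ_j}(Z_l+c_{jl}s),\qquad|c_{jl}|\le1/(2\pi).
\end{equation}

Let $a_j=\sqrt\pi(Z_j+iZ_{d+j})$ for $j\le d$, and let
$\cN=\sum_{j\le d}a_j^*a_j$. The Hermite functions form an orthonormal basis of
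eigenvectors of $\cN$, the eigenvalue being the total degree. The operator $a_j$
lowers the degree by one, and $a_j^*$ raises it by one. The space $\cD$ is the
domain of $\cN^{1/2}$, and
\[
\sum_{j\le d}\|a_jf\|^2=\|\cN^{1/2}f\|^2,\qquad
\|a_j^*f\|^2=\|a_jf\|^2+\|f\|^2,\qquad f\in\cD.
\]
We denote by $Q_k$ the orthogonal projection onto the span of the Hermite
functions of degree at most $k$. Its rank is $\binom{k+d}d$.

The first lemma accounts for condition \eqref{bla}.

\begin{lemma}\label{necessary}
If $(e_n)\subset\cD$ is a Riesz basis of unit vectors with
$\Delta(e_n)\le\sigma$, then the points $z_n=\mu(e_n)$ satisfy \eqref{bla}.
\end{lemma}

\begin{proof}
Let $J=(1+\cN)^{-1/2}$. Since $\|a_jJ\|\le1$ and $\|a_j^*J\|\le1$, we have
$\|Z_jJ\|\le1$ for all $j\le2d$. Taking adjoints, $\|JZ_jf\|\le\|f\|$ for
$f\in\cD$. Hence
\[
|z_{n,j}|\,\|Je_n\|\le\|JZ_je_n\|+\|J(Z_j-z_{n,j})e_n\|\le1+\sigma,
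\]
and so $(1+|z_n|^2)\|Je_n\|^2\le1+2d(1+\sigma)^2$. If the series in \eqref{bla}
converged, then $J$ would be a Hilbert--Schmidt operator, because $(e_n)$ is a
Riesz basis. But $(1+k)^{-1/2}$ is an eigenvalue of $J$ for every $k\ge0$.
\end{proof}

We will also need two ways of measuring concentration. For a unit vector
$f\in\cD$ and $R\ge1$ set
\[
\omega_R(f)=\sum_{j=1}^{2d}
\bigl\|f-e^{-(Z_j-\mu_j(f))^2/(2R^2)}f\bigr\|^2.
\]

\begin{lemma}\label{tails}
Let $f\in\cD$ be a unit vector.
\begin{itemize}
\item[(a)] One has $\sum_{l=0}^\infty4^l\omega_{2^l}(f)\le6d\,\Delta(f)^2$.
\item[(b)] If $\rho>0$, $|\mu(f)|\le\rho$ and $k\ge\pi(\rho+\sqrt\rho)^2$, then
\[
\|f-Q_kf\|^2\le4d\,\Delta(f)^2/\rho.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For real $t$,
\[
\sum_{l\ge0}4^l\bigl(1-e^{-t^2/(2\cdot4^l)}\bigr)^2
\le\sum_{l\ge0}\min\{4^l,\,t^4/4^l\}\le3t^2.
\]
Now (a) follows from the spectral theorem for each $Z_j-\mu_j(f)$.

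To prove (b), let $u=f-Q_kf$ and $\alpha_j=\sqrt\pi(\mu_j(f)-i\mu_{d+j}(f))$.
Then $\|(a_j^*-\alpha_j)f\|\le2\sqrt\pi\Delta(f)$. As
$a_j^*u=(1-Q_{k+1})a_j^*f$, we get
$\|a_j^*u\|\le|\alpha_j|\,\|u\|+2\sqrt\pi\Delta(f)$. Therefore
\[
\sqrt k\,\|u\|\le\Bigl(\sum_{j\le d}\|a_j^*u\|^2\Bigr)^{1/2}
\le\sqrt\pi\rho\|u\|+2\sqrt{\pi d}\,\Delta(f).
\]
It remains to note that $\sqrt k-\sqrt\pi\rho\ge\sqrt{\pi\rho}$.
\end{proof}

\section{Density of the means}

The aim of this section is to prove Theorem \ref{density}. Until its final step
the argument deals with a finite family. So let $\psi_1,\dots,\psi_N\in\cD$ be a
Riesz sequence of unit vectors with bounds $A,B$, and suppose that
\[
z_n=\mu(\psi_n),\qquad|z_n|\le\rho,\qquad\Delta(\psi_n)\le\sigma,
\qquad1\le n\le N,
\]
where $\rho\ge1$. The letter $C$ stands for constants depending only on $d$, $A$
and $B$. Put
\[
k=\lceil\pi(\rho+\sqrt\rho)^2\rceil,\qquad k'=k+\lceil\sqrt k\,\rceil,
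\qquad V(\rho)=\rank Q_{k'+1}.
\]
Note that
\begin{equation}\label{volume}
V(\rho)/|B_\rho|\to1,\qquad\rho\to\infty.
\end{equation}

Define $\Psi:\C^N\to\cD$ by $\Psi\delta_n=\psi_n$. Let $\Lambda_j$ be the
diagonal matrix with entries $z_{1,j},\dots,z_{N,j}$. For a linear map
$S:\C^N\to\cD$ write
\[
\partial_jS=Z_jS-S\Lambda_j.
\]
The columns of $\partial_j\Psi$ have norm at most $\sigma$, but its operator
norm may be large. Our first step is to gain control of the operator norm by
smoothing $\Psi$ at a scale $R$.

\begin{lemma}\label{smooth}
For every $R\ge1$ there is a linear map $T:\C^N\to\ran Q_{k'}$ such that
\begin{itemize}
\item[(i)] $\|T\|\le\sqrt B$ and $\|\partial_jT\|\le CR$ for $1\le j\le2d$;
\item[(ii)] $\|\Psi-T\|_{\rm HS}^2\le
C\bigl(N\sigma^2/\rho+\sum_{n=1}^N\omega_R(\psi_n)\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian density on $\R$, and set
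\[
M_j(S)=\int_\R e^{isZ_j/R}\,S\,e^{-is\Lambda_j/R}\,\gamma(s)\,ds.
\]
Then $\|M_j(S)\|\le\|S\|$ and
$M_j(S)\delta_n=e^{-(Z_j-z_{n,j})^2/(2R^2)}S\delta_n$. If $S$ takes values in
$\cD$, then so does $M_j(S)$. Integration by parts gives
\[
\partial_jM_j(S)=iR\int_\R e^{isZ_j/R}\,S\,e^{-is\Lambda_j/R}\,\gamma'(s)\,ds,
\]
so $\|\partial_jM_j(S)\|\le R\|S\|$. For $l\ne j$, it follows from \eqref{weyl}
that $\|\partial_lM_j(S)\|\le\|\partial_lS\|+\|S\|$. Consequently, the map
$S=M_1\cdots M_{2d}(\Psi)$ satisfies
\[
\|S\|\le\sqrt B,\qquad\|\partial_jS\|\le(R+2d)\sqrt B.
\]

Let $h$ be the continuous function equal to $1$ on $(-\infty,k]$, equal to $0$
on $[k',\infty)$, and affine in between. Define $T=h(\cN)S$. The commutator
\[
[a_j,h(\cN)]=a_j\bigl(h(\cN)-h(\cN-1)\bigr)
\]
has norm at most $\sqrt{k'}/(k'-k)\le2$. Hence $\|[Z_j,h(\cN)]\|\le2$ for all
$j\le2d$, and (i) follows.

For contractions $X_0,\dots,X_m$ one has
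$\|f-X_0\cdots X_mf\|\le\sum_j\|f-X_jf\|$. Thus
\[
\|\psi_n-T\delta_n\|\le\|\psi_n-Q_k\psi_n\|+\bigl(2d\,\omega_R(\psi_n)\bigr)^{1/2},
\]
and Lemma \ref{tails}(b) yields (ii).
\end{proof}

If $T$ were bounded below, its range would be invariant under $Z_j$ up to an
error of norm at most $CR$ and rank at most $V(\rho)-N$. The commutation
relation does not allow such an error to be too small. In general $T$ has some
small singular values, and we compensate for them by enlarging the space.

\begin{proposition}\label{scale}
For every $R\ge1$,
\begin{equation}\label{onescale}
1\le CR^2\Bigl(\Bigl(\frac{V(\rho)}N-1\Bigr)_++\frac{\sigma^2}\rho
+\frac1N\sum_{n=1}^N\omega_R(\psi_n)\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $T$ be given by Lemma \ref{smooth}, and let $G=T^*T$.

\smallskip
\emph{Step 1: the small singular values.}
Fix $\chi\in C_c^\infty(\R)$, depending only on $A$, such that $0\le\chi\le1$,
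$\chi=1$ on $[0,A/8]$ and $\chi=0$ on $[A/4,\infty)$. Put $F=\chi(G)$ and
$m=\rank F$. If $u$ is a unit eigenvector of $G$ with eigenvalue less than
$A/4$, then $\|(\Psi-T)u\|\ge\sqrt A/2$. Hence
\begin{equation}\label{rankF}
m\le4A^{-1}\|\Psi-T\|_{\rm HS}^2.
\end{equation}
Since $[\Lambda_j,G]=T^*\partial_jT-(\partial_jT)^*T$, we have
$\|[\Lambda_j,G]\|\le CR$. Writing $\chi$ as a Fourier integral and using
$\|[\Lambda_j,e^{itG}]\|\le|t|\,\|[\Lambda_j,G]\|$, we obtain
$\|[\Lambda_j,F]\|\le CR$.

\smallskip
\emph{Step 2: an almost invariant subspace.}
On $L^2(\R^d)\oplus\C^N$ consider the operators
$\widetilde Z_j=Z_j\oplus\Lambda_j$, and let $\widetilde Tu=(Tu,Fu)$ for
$u\in\C^N$. Then
\[
\widetilde T^*\widetilde T=G+F^2\ge A/8,\qquad
\|\widetilde Z_j\widetilde T-\widetilde T\Lambda_j\|\le CR.
\]
So $E=\ran\widetilde T$ has dimension $N$. Let $\Pi$ be the orthogonal
projection onto $E$, and define operators with domain $E$ by
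\[
H_j=\Pi\widetilde Z_j|_E,\qquad X_j=(1-\Pi)\widetilde Z_j|_E.
\]
From $X_j\widetilde T=(1-\Pi)(\widetilde Z_j\widetilde T-\widetilde T\Lambda_j)$
we get $\|X_j\|\le CR$. Moreover,
\[
E+\widetilde Z_jE\subset\ran Q_{k'+1}\oplus(\ran F+\Lambda_j\ran F).
\]
Hence $\rank X_j=\dim(E+\widetilde Z_jE)-N\le V(\rho)+2m-N$, and
\begin{equation}\label{upper}
\|X_j\|_{\rm HS}^2\le CR^2\bigl(V(\rho)-N+2m\bigr).
\end{equation}

\smallskip
\emph{Step 3: the commutation relation.}
Let $\xi_n=(f_n,u_n)$, $1\le n\le N$, be an orthonormal basis of $E$. The $f_n$
are Schwartz functions, and $\Lambda_1$ commutes with $\Lambda_{d+1}$. So
\[
{\rm Im}\,\langle\widetilde Z_{d+1}\xi_n,\widetilde Z_1\xi_n\rangle
=\frac{\|f_n\|^2}{4\pi}.
\]
On the other hand,
\[
\sum_{n=1}^N\langle\widetilde Z_{d+1}\xi_n,\widetilde Z_1\xi_n\rangle
=\tr(H_1H_{d+1})+\tr(X_1^*X_{d+1}).
\]
The first trace is real, as $H_1$ and $H_{d+1}$ are selfadjoint. Each $u_n$ is
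the projection of $\xi_n$ onto the $m$-dimensional space $\{0\}\oplus\ran F$, so
$\sum_n\|u_n\|^2\le m$. Therefore
\[
N-m\le\sum_{n=1}^N\|f_n\|^2\le4\pi\|X_1\|_{\rm HS}\|X_{d+1}\|_{\rm HS}.
\]
By \eqref{upper}, $N\le CR^2\bigl((V(\rho)-N)_++m\bigr)$. Now \eqref{onescale}
follows from \eqref{rankF} and Lemma \ref{smooth}(ii).
\end{proof}

It remains to add up the contributions of different scales.
\medskip

\emph{Proof of Theorem \ref{density}.}
Let $D$ be the density in \eqref{gap}. We may assume that $0<D\le\infty$. There
are balls of radii $\rho_i\to\infty$, and finite subfamilies of $N_i$ functions
with means in these balls, such that $N_i/|B_{\rho_i}|\to D$. Applying a
suitable $W(\lambda)$ to each subfamily, we may suppose that the balls are
centred at the origin.

Fix an integer $p\ge1$, and sum \eqref{onescale} over $R=2^l$, $0\le l<p$. By
Lemma \ref{tails}(a),
\[
p\le C4^p\Bigl(\Bigl(\frac{V(\rho_i)}{N_i}-1\Bigr)_+
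+\frac{\sigma^2}{\rho_i}\Bigr)+C\sigma^2.
\]
Letting $i\to\infty$ and using \eqref{volume}, we obtain
\[
p\le C4^p(D^{-1}-1)_++C\sigma^2,
\]
where we may take $C\ge1$. With this $C$, choose $p=\lceil C\sigma^2\rceil+1$.
Then $D^{-1}-1\ge C^{-1}4^{-p}$, and so $D\le1-(2C)^{-1}4^{-p}$. Since
$\sigma^2\ge1/(4\pi)$ by Heisenberg's inequality, this gives \eqref{gap} with a
larger constant.
\hfill$\qed$

\begin{remark}
A Riesz basis of the form $(W(\lambda_n)g)_n$ has index set of density one
\cite{RS}. So Theorem \ref{density} forces $g\notin\cD$, which for the lattice
$\Z^2$ is the classical Balian--Low theorem.
\end{remark}

\section{Bases with prescribed means and dispersions}

In this section we prove Theorem \ref{exact} and then deduce Theorem \ref{main}.
The basis will be assembled from the following familiar orthonormal system.

\begin{lemma}\label{gabor}
Let $\alpha>1$ and $\Gamma=\alpha\Z^d\times\Z^d$. There is
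$g\in C_c^\infty(\R^d)$ such that the functions $\varphi_\lambda=W(\lambda)g$,
$\lambda\in\Gamma$, are orthonormal. The orthogonal complement $H_0$ of their
span contains a dense set of Schwartz functions.
\end{lemma}

\begin{proof}
Take a real $b\in C_c^\infty(-\alpha/2,\alpha/2)$ which is positive on
$[-1/2,1/2]$. Put
\[
g_0(t)=b(t)\Bigl(\sum_{l\in\Z}b(t+l)^2\Bigr)^{-1/2},\qquad
g(x)=g_0(x_1)\cdots g_0(x_d).
\]
The $\Z^d$-periodization of $g^2$ equals $1$, so the integer modulations of $g$
are orthonormal. The translates of $g$ along $\alpha\Z^d$ have disjoint
supports. If $f$ is a Schwartz function, then
$\langle f,\varphi_\lambda\rangle$ decays faster than any power of $|\lambda|$.
Hence the projection $f-\sum_\lambda\langle f,\varphi_\lambda\rangle\varphi_\lambda$
of $f$ onto $H_0$ is a Schwartz function, and such projections are dense in
$H_0$.
\end{proof}

From now on let $z$ be as in Theorem \ref{exact}. Choose $D$ and $\alpha>1$ with
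$D^+(z)<D<\alpha^{-d}$, and apply Lemma \ref{gabor}. For $L>0$ consider the
cubes and the index sets
\[
\Omega_m=Lm+[-L/2,L/2)^{2d},\qquad I_m=\{n:z_n\in\Omega_m\},\qquad m\in\Z^{2d}.
\]
For some $r>0$, every ball of radius $r$ contains at most $D|B_r|$ terms of $z$.
Integrating over the centres of the balls that meet $\Omega_m$, we get
$\#I_m\le D(L+2r)^{2d}$. Also
$\#(\Gamma\cap\Omega_m)=(\alpha^{-d}+o(1))L^{2d}$ as $L\to\infty$, uniformly in
$m$. So we can fix $L$ and $N_0$ such that
\[
\#I_m+6d\le\#(\Gamma\cap\Omega_m)\le N_0,\qquad m\in\Z^{2d}.
\]
In each $\Gamma\cap\Omega_m$ select pairwise distinct points
\[
\lambda(n)\quad(n\in I_m),\qquad
\lambda_j^+(m),\ \lambda_j^-(m),\ \lambda_j^0(m)\quad(1\le j\le2d).
\]

Next we fix the constants. Let
\[
\kappa=L+\max_j\|Z_jg\|,\qquad M=N_0\kappa+L+2.
\]
Let $K\ge4dN_0(M+1)$ be an integer multiple of $L$, and set
\[
\sigma_0=M+\sqrt{MK}.
\]
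All these choices depend only on $z$. Given a bounded family
$\sigma_{n,j}\ge\sigma_0$, put $\sigma_1=\sup_{n,j}\sigma_{n,j}$, and let
$K'\ge\max\{K,(\sigma_1+M)^2\}$ be another integer multiple of $L$.

To the cube $\Omega_m$ we attach the functions $\varphi_{\lambda(n)}$,
$n\in I_m$, and $6d$ spare functions borrowed from distant cubes:
\[
u_j^\pm=\varphi_{\lambda_j^\pm(m\pm(K/L)\delta_j)},\qquad
v_j=\varphi_{\lambda_j^0(m+(K'/L)\delta_j)},\qquad1\le j\le2d.
\]
Let $E_m$ be the span of all functions attached to $\Omega_m$. No point of
$\Gamma$ is used twice. So the spaces $E_m$ are mutually orthogonal, and
$\dim E_m\le N_0$.

The next proposition is the inductive step of the construction. It realizes the
data belonging to one cube exactly, while allowing one of the vectors to have a
given component outside $E_m$.

\begin{proposition}\label{block}
Let $m\in\Z^{2d}$, $n_0\in I_m$, and $Y_j=Z_j-Lm_j$. Suppose that $y\in\cD$
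satisfies
\begin{equation}\label{small}
y\perp E_m,\qquad\|y\|\le1/2,\qquad\|Y_jy\|\le1,\quad1\le j\le2d.
\end{equation}
Then there are orthonormal vectors $e_n$, $n\in I_m$, satisfying \eqref{data},
such that $e_{n_0}\in y+E_m$ and $e_n\in E_m$ for $n\ne n_0$.
\end{proposition}

\begin{proof}
For $n\in I_m$ and $1\le j\le2d$ introduce parameters
\[
x_{n,j}\in[-M,M],\qquad s_{n,j}\in[\sigma_{n,j}-M,\sigma_{n,j}+M].
\]
Together they range over a compact box $\mathcal B$. Define
\[
p_{n,j}^\pm=\frac{M\pm x_{n,j}}{2K},\qquad
q_{n,j}=\frac{s_{n,j}^2-MK}{(K')^2}.
\]
By the choice of $\sigma_0$ and $K'$, we have $0\le q_{n,j}\le1/K'$. Put
$y_{n_0}=y$, put $y_n=0$ for $n\ne n_0$, and let
\[
w_n=y_n+\sum_{j=1}^{2d}\Bigl(\sqrt{p_{n,j}^+}\,u_j^+
+\sqrt{p_{n,j}^-}\,u_j^-+\sqrt{q_{n,j}}\,v_j\Bigr).
\]
The Gram matrix $G$ of $(w_n)_{n\in I_m}$ is real and positive semidefinite, and
\[
\tr G\le\frac14+2dN_0\,\frac{M+1}K\le\frac34.
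\]
So we can define
\[
e_n=w_n+\sum_{l\in I_m}\bigl((1-G)^{1/2}\bigr)_{ln}\,\varphi_{\lambda(l)},
\qquad n\in I_m.
\]
These vectors are orthonormal, since every $w_n$ is orthogonal to every
$\varphi_{\lambda(l)}$, $l\in I_m$. They lie in a fixed finite-dimensional
subspace of $\cD$ and depend continuously on the parameters.

If $\lambda\in\Gamma\cap\Omega_{m'}$, then
$\|(Z_j-Lm'_j)\varphi_\lambda\|\le\kappa$. Thus, up to errors of norm at most
$\kappa$, the operator $Y_j$ multiplies $u_j^\pm$ by $\pm K$, multiplies $v_j$
by $K'$, and annihilates the other functions attached to $\Omega_m$. The
coefficients of $e_n$ with respect to these functions have modulus at most $1$.
Using \eqref{small}, we conclude that
\[
\|Y_je_n-\zeta_{n,j}\|\le N_0\kappa+1,
\]
where
\[
\zeta_{n,j}=K\sqrt{p_{n,j}^+}\,u_j^+-K\sqrt{p_{n,j}^-}\,u_j^-
+K'\sqrt{q_{n,j}}\,v_j.
\]
Here $\langle\zeta_{n,j},e_n\rangle=x_{n,j}+K'q_{n,j}$ and
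$\|\zeta_{n,j}\|=s_{n,j}$. Hence
\begin{equation}\label{close}
|\langle Y_je_n,e_n\rangle-x_{n,j}|\le M-L,\qquad
\bigl|\,\|Y_je_n\|-s_{n,j}\bigr|\le M-L.
\end{equation}

Let $x_{n,j}^*=z_{n,j}-Lm_j$ and
$s_{n,j}^*=(\sigma_{n,j}^2+(x_{n,j}^*)^2)^{1/2}$. Then $|x_{n,j}^*|\le L$ and
$|s_{n,j}^*-\sigma_{n,j}|\le L$. By \eqref{close}, the continuous map
\[
x_{n,j}\mapsto x_{n,j}^*+x_{n,j}-\langle Y_je_n,e_n\rangle,\qquad
s_{n,j}\mapsto s_{n,j}^*+s_{n,j}-\|Y_je_n\|
\]
sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point. At
this point $\langle Y_je_n,e_n\rangle=x_{n,j}^*$ and $\|Y_je_n\|=s_{n,j}^*$ for
all $n$ and $j$, which is \eqref{data}.
\end{proof}

We now pass through the cubes in order of their distance from the origin,
choosing the vectors $y$ so that the resulting system is complete.
\medskip

\emph{Proof of Theorem \ref{exact}.}
List the indices $m$ with $I_m\ne\emptyset$ as $m(1),m(2),\dots$, in such a way
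that the numbers
\[
\rho_i=1+L(|m(i)|+d)
\]
are non-decreasing. Then $\rho_i\to\infty$. For $n\in I_{m(i)}$ we have
$|z_n|\le\rho_i\le1+|z_n|+2dL$. Since $\#I_m\le N_0$, condition \eqref{bla}
implies that
\begin{equation}\label{diverge}
\sum_{i=1}^\infty\rho_i^{-2}=\infty.
\end{equation}
Write $E^{(i)}=E_{m(i)}$, and let $\eta=1/(7\sigma_1)$. Note that $\sigma_1\ge1$.

At step $i$ we construct the vectors $e_n$, $n\in I_{m(i)}$, by Proposition
\ref{block}. We denote the distinguished vector $e_{n_0}$ of this step by
$e^{(i)}$. Let $\Pi_i$ be the orthogonal projection onto the span of the vectors
constructed in the first $i$ steps. We keep the following property:
\begin{itemize}
\item[$(*)$] the vectors constructed in the first $i$ steps are orthonormal,
belong to $\cD$, and are orthogonal to $E^{(l)}$ for all $l>i$.
\end{itemize}
It is preserved whenever the vector $y$ used at step $i$ is orthogonal to
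$\ran\Pi_{i-1}$ and to all $E^{(l)}$, $l\ge i$. In particular, we may always
take $y=0$. Such a step will be called idle.

Let $\mathcal F$ consist of all $\varphi_\lambda$, $\lambda\in\Gamma$, and of a
countable dense set of Schwartz functions in $H_0$. Then $\mathcal F\subset\cD$
spans a dense subspace of $L^2(\R^d)$. Each of its elements is orthogonal to all
but at most one of the spaces $E^{(l)}$.

\smallskip
\emph{Claim.} Let $f\in\mathcal F$. After any finite number of steps, the
construction can be continued for finitely many further steps so that the
squared distance from $f$ to the span of the constructed vectors is multiplied
by at most $e^{-\eta^2}$.
\smallskip

To prove the claim, first make idle steps until $f$ is orthogonal to all unused
spaces $E^{(l)}$. Let $r\in\cD$ be the component of $f$ orthogonal to the
vectors constructed so far. If $r=0$, there is nothing to prove. Otherwise,
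rescaling $f$, we may assume that $\|r\|=1$. Further idle steps do not change
$r$. So we may also assume that the number $i_0$ of completed steps satisfies
$\rho_{i_0+1}\ge\max_j\|Z_jr\|$. By \eqref{diverge}, there is $i_1>i_0$ with
\[
1\le\sum_{i_0<i\le i_1}\rho_i^{-2}\le2.
\]
Write $r_i=f-\Pi_if$, so that $r_{i_0}=r$. At the steps $i_0<i\le i_1$ we use
\[
y=t_i\,\frac{r_{i-1}}{\|r_{i-1}\|},\qquad t_i=\frac\eta{\rho_i}.
\]

Let us check by induction that this is allowed. If it has been done at step $l$,
then $\langle r_{l-1},e^{(l)}\rangle=t_l\|r_{l-1}\|$, while the other vectors of
that step are orthogonal to $r_{l-1}$. Hence
\begin{equation}\label{residual}
r_l=r_{l-1}-t_l\|r_{l-1}\|e^{(l)},\qquad\|r_l\|^2=(1-t_l^2)\|r_{l-1}\|^2.
\end{equation}
So before step $i$ we have
\[
r_{i-1}=r-\sum_{i_0<l<i}\beta_le^{(l)},\qquad0\le\beta_l\le t_l,
\]
where
\[
\sum_l\beta_l^2\le2\eta^2,\qquad
\sum_l\beta_l\le\eta\rho_i\sum_l\rho_l^{-2}\le2\eta\rho_i.
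\]
In particular, $\|r_{i-1}\|^2\ge1-2\eta^2\ge1/4$. The vectors $e^{(l)}$ are
orthonormal, with $|\mu_j(e^{(l)})|\le\rho_i$ and $\Delta_j(e^{(l)})\le\sigma_1$.
Therefore
\begin{align*}
\|Z_jr_{i-1}\|&\le\|Z_jr\|+\Bigl\|\sum_l\beta_l\mu_j(e^{(l)})e^{(l)}\Bigr\|
+\sigma_1\sum_l\beta_l\\
&\le\rho_i+\sqrt2\,\eta\rho_i+2\eta\sigma_1\rho_i\le3\rho_i.
\end{align*}
It follows that $\|(Z_j-Lm(i)_j)y\|\le t_i(6\rho_i+\rho_i)=7\eta\le1$, and
clearly $\|y\|\le1/2$. The vector $r_{i-1}$ is orthogonal to $\ran\Pi_{i-1}$. By
$(*)$ it is also orthogonal to all $E^{(l)}$, $l\ge i$. Thus \eqref{small} holds
and $(*)$ is preserved.

By \eqref{residual},
\[
\|r_{i_1}\|^2=\prod_{i_0<i\le i_1}(1-t_i^2)\le e^{-\eta^2},
\]
and the claim is proved.

\smallskip
Take a sequence in which every element of $\mathcal F$ occurs infinitely often.
Apply the claim to its terms in turn, inserting an idle step after each
application. Then every cube $\Omega_{m(i)}$ is eventually treated, and we
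obtain an orthonormal sequence $(e_n)_{n=1}^\infty$ satisfying \eqref{data}.
Since $\eta$ is fixed, the closed span of this sequence contains $\mathcal F$.
Hence it is a basis.
\hfill$\qed$
\medskip

The main theorem is now a matter of collecting the pieces.
\medskip

\emph{Proof of Theorem \ref{main} and Corollary \ref{lattice}.}
Clearly (i) implies (ii). By Theorem \ref{density} and Lemma \ref{necessary},
(ii) implies (iii). By Theorem \ref{exact} with $\sigma_{n,j}=\sigma_0$, (iii)
implies (i). A full rank lattice satisfies \eqref{bla} because $2d\ge2$, and its
density is the reciprocal of its covolume.
\hfill$\qed$

\begin{remark}
Let $d=1$. A sequence of finite upper density contained in a strip cannot
satisfy \eqref{bla}, so Theorem \ref{main} includes Powell's theorem quoted in
the introduction. On the other hand, the points of $2\Z^2$ lying in an
arbitrarily narrow sector are the means of an orthonormal basis with bounded
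dispersions.
\end{remark}

\section{Sharpness of the logarithmic bound}

We conclude by showing that the dependence on $\sigma$ in Theorem \ref{density}
is optimal up to the value of $C$. The example is the canonical
orthonormalization of a lattice of Gaussians. It suffices to treat $d=1$, since
tensor products give examples in all dimensions.

\begin{proposition}\label{sharp}
Let $0<\e\le1/2$, $\beta=(1-\e)^{-1/2}$ and $\Gamma=\beta\Z^2$, so that $\Gamma$
has density $1-\e$. There is $\psi\in\cD$ such that the functions
$W(\lambda)\psi$, $\lambda\in\Gamma$, are orthonormal and
$\Delta(\psi)^2\le C\log(1/\e)$, where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $g(x)=2^{1/4}e^{-\pi x^2}$, and define operators from $\ell^2(\Gamma)$ to
$L^2(\R)$ by
\[
T\delta_\lambda=W(\lambda)g,\qquad T_j\delta_\lambda=W(\lambda)Z_jg,\qquad j=1,2.
\]
By Schur's test applied to the Gram matrices, their norms are bounded
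independently of $\e$. By \cite{SW}, the time-frequency shifts of $g$ along a
uniformly separated set of upper density less than one form a Riesz sequence. So
in the polar decomposition $T=U|T|$ the operator $|T|$ is invertible and $U$ is
an isometry.

The operators $T$ and $T_j$ intertwine $W(\lambda)$, $\lambda\in\Gamma$, with the
same unitary twisted translations of $\ell^2(\Gamma)$. Hence so does $U$. With
$\psi=U\delta_0$, the functions $W(\lambda)\psi=U\delta_\lambda$ are therefore
orthonormal. Let $\mathcal M$ be the commutant of the twisted translations. It
carries the faithful trace $X\mapsto\langle X\delta_0,\delta_0\rangle$, and we
write $\|X\|_2=\|X\delta_0\|$. We first show that
\begin{equation}\label{polar}
\|Z_j\psi\|\le3\|T_j\|\,\bigl\||T|^{-1}\bigr\|_2.
\end{equation}

Let $\Lambda_j$ be multiplication by $\lambda_j$ on $\ell^2(\Gamma)$. On its
domain, $Z_jT=T_j+T\Lambda_j$. The matrix of $T^*T$ has Gaussian decay off the
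diagonal. So $T^*T$ preserves the domain of $\Lambda_j$ and has a bounded
commutator with $\Lambda_j$. By the holomorphic functional calculus, the same is
true of $|T|$ and $|T|^{-1}$. Put $X=U^*T_j$ and $Y=[\Lambda_j,|T|]$. Both belong
to $\mathcal M$, since conjugation by a twisted translation changes $\Lambda_j$
by a scalar. Moreover,
\[
|T|Y+Y|T|=[\Lambda_j,T^*T]=|T|X-X^*|T|.
\]
Left and right multiplication by $|T|$ define commuting positive invertible
operators $\mathsf L$ and $\mathsf R$ on $L^2(\mathcal M)$. In these terms,
\[
Y|T|^{-1}=\mathsf L(\mathsf L+\mathsf R)^{-1}\bigl(X|T|^{-1}\bigr)
-\mathsf R(\mathsf L+\mathsf R)^{-1}\bigl(X^*|T|^{-1}\bigr).
\]
Hence $\|Y|T|^{-1}\|_2\le2\|T_j\|\,\||T|^{-1}\|_2$. As $\Lambda_j\delta_0=0$, we
have
\[
Z_j\psi=T_j|T|^{-1}\delta_0+T[\Lambda_j,|T|^{-1}]\delta_0
=T_j|T|^{-1}\delta_0-UY|T|^{-1}\delta_0,
\]
and \eqref{polar} follows.

To estimate $\||T|^{-1}\|_2$, we use the Bargmann transform
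\cite[Chapter 1]{Folland}. It is a unitary map $f\mapsto\Phi$ of $L^2(\R)$ onto
the space of entire functions square integrable with the weight $e^{-\pi|w|^2}$.
It satisfies $\langle f,g\rangle=\Phi(0)$ and
\[
|\langle f,W(\lambda)g\rangle|
=|\Phi(\lambda_1-i\lambda_2)|\,e^{-\pi|\lambda|^2/2}.
\]
Let $\mathfrak s$ be the Weierstrass sigma function of $\Z+i\Z$. It vanishes on
this lattice, $\mathfrak s'(0)=1$, and $|\mathfrak s(w)|e^{-\pi|w|^2/2}$ is doubly
periodic. Take $\Phi(w)=\beta\,\mathfrak s(w/\beta)/w$. Since
$1-\beta^{-2}=\e$, this function is the transform of some $f$ with
\[
\|f\|^2\le C\int_{\R^2}\frac{e^{-\pi\e|w|^2}}{1+|w|^2}\,dw\le C\log(1/\e).
\]
Also $T^*f=\delta_0$, so $|T|^{-1}\delta_0=U^*f$ and
$\||T|^{-1}\|_2\le\|f\|$. Since $\Delta_j(\psi)\le\|Z_j\psi\|$, the required
bound follows from \eqref{polar}.
\end{proof}

\end{document}
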